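\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Sharp endpoint convolution estimates for complex polynomial curves and real convex curves in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the strong-type endpoint estimate for convolution with affine arclength measure on complex polynomial and rational curves in every dimension. For curves of degree $N$ the operator norm is at most $C_dN$, and this growth is optimal. For polynomial curves we also find the exact range of Lorentz space estimates at the endpoint. In the real case we show that no algebraic hypothesis is needed: the strong-type endpoint estimate holds for every convex $C^d$ curve in $\R^d$, with a constant depending only on $d$.
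\end{abstract}

\section{Introduction and Statement of Main Theorems}

Let $\K$ be $\C$ or $\R$, and let $n$ be its real dimension. Fix $d\geq2$ and put $D=d(d+1)/2$. To a curve $\Gamma$ in $\K^d$ we attach the torsion $L_\Gamma=\det(\Gamma',\dots,\Gamma^{(d)})$, the weight $\lambda=|L_\Gamma|^{n/D}$, the affine arclength measure $d\sigma=\lambda(t)\,dt$, and the operator
\[
T_\Gamma f(y)=\int f(y-\Gamma(t))\,\lambda(t)\,dt .
\]
Here $dt$ is Lebesgue measure on $\K$, and the integral runs over the whole domain of $\Gamma$. The endpoint exponents are
\[
p_d=\frac Dd=\frac{d+1}2,\qquad q_d=\frac D{d-1}=\frac{d(d+1)}{2(d-1)} .
\]
We call $\Gamma$ rational of degree at most $N$ if $\Gamma=(P_1,\dots,P_d)/P_0$ for polynomials $P_i$ of degree at most $N$.

\begin{thm}\label{main}
Let $(1/p,1/q)$ lie on the closed segment joining $(1/p_d,1/q_d)$ to $(1/q_d',1/p_d')$. Every rational curve $\Gamma$ in $\K^d$ of degree at most $N$ satisfies
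\[
\|T_\Gamma f\|_{L^q(\K^d)}\leq C_d\,N\,\|f\|_{L^p(\K^d)} .
\]
For every $N\geq d$ there is a polynomial curve of degree at most $N$ for which the norm is at least $c_dN$, where $c_d>0$.
\end{thm}

Interpolation with the trivial $L^p\to L^p$ bounds gives the local estimates.

\begin{cor}
Let $(1/p,1/q)$ lie in the closed convex hull of this segment, $(0,0)$ and $(1,1)$, and put $\vartheta=D(1/p-1/q)$. If the integral defining $T_\Gamma$ is restricted to a Borel set $U$, then the $L^p\to L^q$ norm is at most $C_dN^\vartheta\sigma(U)^{1-\vartheta}$.
\end{cor}

Meade \cite[Theorem 1.1]{M} considered polynomial curves in $\C^3$. He obtained strong-type bounds on the open segment and restricted weak-type bounds at its ends, with an unspecified dependence on $N$. Before that, Chung and Ham \cite{CH} had proved endpoint bounds for $(z,\dots,z^{d-1},z^N)$, and for $(z,z^2,\phi(z))$ with $\phi$ a polynomial. They also showed that the range of exponents cannot be enlarged. De Dios Pont \cite{dD1,dD2} proved uniform Fourier restriction estimates for complex polynomial curves in all dimensions, and raised the convolution problem in \cite{dD1}.

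For real curves, Christ \cite{C1} proved the restricted weak-type estimate for the moment curve $(t,\dots,t^d)$, and Stovall \cite{S1} proved the strong-type estimate. Real polynomial curves were treated by Oberlin \cite{O1} for $d=2$, by Dendrinos, Laghi and Wright \cite{DLW} for $d=3$, and by Stovall \cite{S2} for $d\geq4$. The last two papers rest on the decomposition theorem of Dendrinos and Wright \cite{DW}, and do not quantify the dependence on $N$. Our proof of Theorem \ref{main} does not decompose the curve.

Our second result concerns Lorentz spaces.

\begin{thm}\label{lorentz}
Let $1\leq u,v\leq\infty$ satisfy $u\leq v$, $u\leq q_d$ and $v\geq p_d$. Every polynomial curve $\Gamma$ in $\K^d$ of degree at most $N$ satisfies
\[
\|T_\Gamma f\|_{L^{q_d,v}(\K^d)}\leq C_{d,N}\|f\|_{L^{p_d,u}(\K^d)} .
\]
If any of the three conditions fails, then the estimate is false for the moment curve.
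\end{thm}

When all three inequalities are strict, this was known for real polynomial curves \cite{DLW,S2} and for the complex curves of \cite{CH}. Cases of equality were known for nondegenerate real curves with $d=2$ \cite{BOS} and $d=3$ \cite{BS}. To our knowledge they are new for $d\geq 4$, even for the real moment curve. We do not determine the growth of $C_{d,N}$ in this theorem.

Finally, we remove the algebraic hypothesis when $\K=\R$. Write $L_k$ for the torsion of $(\Gamma_1,\dots,\Gamma_k)$.

\begin{thm}\label{convex}
Let $I$ be an open interval and $\Gamma\in C^d(I;\R^d)$. Suppose that either
\begin{itemize}
\item[(a)] $L_1,\dots,L_d$ have no zeros in $I$, or
\item[(b)] $\Gamma$ is convex, that is, no affine hyperplane contains $\Gamma(t)$ for more than $d$ values of $t$.
\end{itemize}
Then $\|T_\Gamma f\|_{L^{q_d}(\R^d)}\leq C_d\|f\|_{L^{p_d}(\R^d)}$.
\end{thm}

In particular, if $L_1\cdots L_d$ has $M$ zeros, then the norm is at most $C_d(M+1)$. Some limit on oscillation is necessary, as the infinite helix shows. Oberlin \cite{O2} treated curves $(t,\dots,t^{d-1},\phi(t))$ with $d\leq4$ under monotonicity and log-concavity hypotheses. Dendrinos and Stovall \cite{DS} proved restricted weak-type bounds in all dimensions under log-concavity hypotheses, and strong-type bounds for monomial-like curves. They left open whether the strong-type bound is uniform for the curves $(t^m,t^{m+1})$, and whether it holds for $(e^{-1/t},te^{-1/t})$. Part (a) answers both questions affirmatively.

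Sections 2--4 prove Theorem \ref{main}, and Section 5 proves Theorem \ref{lorentz}. Section 6 proves Theorem \ref{convex} by a separate argument. We write $X\lesssim Y$ or $X=O(Y)$ if $X\leq CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. Constants depend only on $d$, except in Section 5, where they may also depend on $N$. From now on $(p,q)=(p_d,q_d)$, so that $1/p-1/q=1/D$.

\section{Filtration of the Exterior Powers}

In Sections 2--4, $\Gamma$ is rational of degree at most $N$ and $L_\Gamma\not\equiv0$. We ignore the finitely many poles of $\Gamma$ and zeros of $L_\Gamma$.

Let $e_0,\dots,e_{d-1}$ be the standard basis of $\K^d$, and let $\Lambda^k$ be the $k$-th exterior power of $\K^d$. Give $e_{i_1}\wedge\dots\wedge e_{i_k}$ the \emph{weight} $i_1+\dots+i_k$. A vector is \emph{homogeneous of weight $m$} if it is a combination of basis vectors of weight $m$. Let $\Lambda^k_{<m}$ be the span of the basis vectors of weight less than $m$.

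Define $M_te_i=\Gamma^{(i+1)}(t)$, and extend $M_t$ to an automorphism of the exterior algebra. Define $Se_i=e_{i+1}$, with $Se_{d-1}=0$, and extend $S$ by $S(v\wedge w)=Sv\wedge w+v\wedge Sw$. The vector $\Gamma^{(d+1)}(t)$ is a combination of $\Gamma'(t),\dots,\Gamma^{(d)}(t)$. Hence, for $v$ homogeneous of weight $m$ and $v'\in\Lambda^k_{<m}$, the product rule gives
\begin{equation}\label{deriv}
\frac d{dt}M_t(v+v')\in M_t\big(Sv+\Lambda^k_{<m+1}\big).
\end{equation}
For a seminorm $Q$ on $\Lambda^k$ and $v$ homogeneous of weight $m$, put
\[
[v]_{Q,t}=\inf\{Q(M_t(v+v')):v'\in\Lambda^k_{<m}\}.
\]

We need two lemmas, which are in the spirit of Gressman's integral estimates \cite{G1,G2}. Both use the fact that every seminorm on $\Lambda^k$ satisfies $Q\sim|\Pi(\cdot)|$ for some linear surjection $\Pi:\Lambda^k\to\K^r$, with constants depending only on $d$.

\begin{lemma}\label{avg}
Let $(Q_t)_{t\in\K}$ be a measurable family of seminorms on $\Lambda^k$ such that $Q=(\int Q_t^n\,dt)^{1/n}$ is finite. Let $\kappa(t)\in[0,\infty]$ be the least constant with $Q_t^n\leq\kappa(t)Q^n$. Then $\int\kappa\,dt\lesssim1$.
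\end{lemma}

\begin{proof}
For almost every $t$, $Q_t$ vanishes on $\ker Q$. If $\Pi$ maps $b_1,\dots,b_r$ to the standard basis, then $\kappa(t)\lesssim\sum_iQ_t(b_i)^n$ for such $t$. The right side has integral $\sum_iQ(b_i)^n\lesssim1$.
\end{proof}

\begin{lemma}\label{bern}
Let $Q$ be a seminorm on $\Lambda^k$. Let $\theta_Q(t)\in[0,\infty]$ be the least constant such that
\[
[Sv]_{Q,t}^n\leq\theta_Q(t)\,[v]_{Q,t}^n\qquad\text{for all homogeneous }v .
\]
Then $\int\theta_Q\,dt\lesssim N$. Moreover, there is a set $Z_Q\subset\C$ of $O(N)$ points such that $\theta_Q(t)\lesssim N^n\dist(t,Z_Q)^{-n}$ for almost every $t$.
\end{lemma}

\begin{proof}
It suffices to treat one weight $m$. The space $W(s)=\Pi M_s\Lambda^k_{<m+1}$ is spanned by $O(1)$ vectors whose entries are rational functions of $s$ of degree $O(N)$. Choose a maximal subfamily which is linearly independent over the field $\K(s)$, and make it the columns of a matrix $X(s)$. Outside a finite set of $s$, these columns are a basis of $W(s)$. If there are no columns, then $[Sv]_{Q,t}=0$ by \eqref{deriv}. Otherwise let $\mathcal U$ be the set of nonconstant ratios of maximal minors of $X$. It consists of $O(1)$ rational functions of degree $O(N)$.

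Fix $t$ outside the finite set. Choose the set of rows $I$ for which $|\det X_I(t)|$ is largest, and put $Y(s)=X(s)X_I(s)^{-1}$. By Cramer's rule, each nonconstant entry of $Y$ is $\pm u$ for some $u\in\mathcal U$ with $|u(t)|\leq1$.

Let $w(s)=\Pi M_s(v+v')$, with $v,v'$ as in \eqref{deriv}. Since $w(s)\in W(s)$, we have $w(s)=Y(s)w_I(s)$ near $t$. Thus $w'(t)-Y'(t)w_I(t)\in W(t)$, and \eqref{deriv} gives
\[
[Sv]_{Q,t}\lesssim\dist(w'(t),W(t))\lesssim\|Y'(t)\|\,Q(M_t(v+v')).
\]
Taking the infimum over $v'$, we find that the least constant for the weight $m$ is
\[
\lesssim\sum_{u\in\mathcal U}|u'(t)|^n\chi_{\{|u(t)|\leq1\}} .
\]
Each $u$ is $O(N)$-to-one and has real Jacobian $|u'|^n$, so each term has integral $O(N)$. Finally, where $|u|\leq1$ we have $|u'|\leq|u'/u|\lesssim N/\dist(t,Z_Q)$, provided $Z_Q$ contains the complex zeros and poles of $u$.
\end{proof}

The constants $\kappa$ and $\theta_Q$ can be computed by testing countably many vectors. They therefore depend measurably on any parameters on which the seminorms depend measurably.

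\section{A Pointwise Geometric Inequality}

Regard $(x,t)\in\K^d\times\K$ as an \emph{edge} joining the \emph{left} vertex $x$ to the \emph{right} vertex $y=x+\Gamma(t)$. Edges carry the measure $dx\,dt=dy\,dt$. Let $\Omega$ be a Borel set of edges whose parameters $t$ lie in a compact set containing no pole of $\Gamma$. As in \cite{C1}, we consider paths $z_0,\dots,z_d$ in which $z_{k-1}$ and $z_k$ are joined by an edge of $\Omega$ with parameter $t_k$. Then
\[
z_d=z_0\pm\sum_{k=1}^d(-1)^k\Gamma(t_k).
\]
For fixed $z_0$, this map has real Jacobian $|J|^n$, where $J=\det(\Gamma'(t_1),\dots,\Gamma'(t_d))$.

Choose a \emph{terminal side}, left or right, on which $z_d$ is to lie. This fixes the side of each $z_k$, and we call the index $k$ left or right accordingly. For a bounded integrable Borel function $h\geq0$, put
\[
\cJ(z_0)=\int_{\text{paths in }\Omega\text{ from }z_0}h(z_d)\,|J|^n\,dt_1\cdots dt_d .
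\]
By B\'ezout's theorem, each value of $z_d$ has at most $(dN)^d$ preimages with $J\neq0$. So if a Borel set $K$ contains the ends of all the paths from $z_0$, then
\begin{equation}\label{bezout}
\cJ(z_0)\lesssim N^d\int_Kh .
\end{equation}

\begin{propn}\label{point}
There are measurable functions $A(x,t),B(y,t)\geq0$, with $\int A(x,t)\,dt\leq1$ for all $x$ and $\int B(y,t)\,dt\leq1$ for all $y$, such that almost every edge of $\Omega$ satisfies
\begin{equation}\label{gi}
h(z)\,\lambda(t)^D\lesssim N^{D-d-1}\,(\sup\cJ)\,A(x,t)^{d-1}B(y,t)^{D-d}\,\theta_{z'}(t).
\end{equation}
Here $z\in\{x,y\}$ is the vertex on the terminal side, $z'$ is the other vertex, and $\theta_{z'}=\theta_Q$ for a seminorm $Q$ depending only on $z'$.
\end{propn}

\begin{proof}
Write $z\cdot t$ for the other end of the edge at a vertex $z$ with parameter $t$. For $z$ on the side of the index $k$, define a seminorm $Q^k_z$ on $\Lambda^k$ by downward recursion:
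\[
Q^d_z(c\,e_0\wedge\dots\wedge e_{d-1})^n=h(z)|c|^n,\qquad
Q^k_z(\omega)^n=\int Q^{k+1}_{z\cdot t}(\omega\wedge\Gamma'(t))^n\,dt .
\]
The integral is over the edges of $\Omega$ at $z$. Unwinding the recursion gives $Q^0_z(1)^n=\cJ(z)$. For $k<d$, let $\kappa^k_z$ and $\theta^k_z$ be the functions which Lemmas \ref{avg} and \ref{bern} attach to $Q^k_z$.

We have $M_t(v\wedge e_0)=M_tv\wedge\Gamma'(t)$, and wedging with $e_0$ preserves weights. Hence, for almost every edge of $\Omega$ at $z$ and all homogeneous $v\in\Lambda^k$,
\begin{equation}\label{two}
[v\wedge e_0]^n_{Q^{k+1}_{z\cdot t},t}\leq\kappa^k_z(t)\,[v]^n_{Q^k_z,t},\qquad
[Sv]^n_{Q^k_z,t}\leq\theta^k_z(t)\,[v]^n_{Q^k_z,t}.
\end{equation}

Let $m_0=0$, and let $m_1,\dots,m_{d-1}$ be nonnegative integers with sum $D-d$. Put $v_0=1$ and $v_{k+1}=(S^{m_k}v_k)\wedge e_0$. Each $e^{sS}$ is an algebra automorphism, and $e^{sS}e_0=\sum_is^ie_i/i!$. Therefore $v_d/\prod m_k!$ is the coefficient of $\prod s_k^{m_k}$ in the Vandermonde expression
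\[
\bigwedge_{i=1}^de^{(s_i+\dots+s_{d-1})S}e_0
=\pm\frac{\prod_{1\leq i<j\leq d}(s_i+\dots+s_{j-1})}{0!\,1!\cdots(d-1)!}\;e_0\wedge\dots\wedge e_{d-1}.
\]
From the factor with $j=i+1$ select $s_i$. From every other factor select a variable with a right index, which is possible because the sides alternate. Let $\prod s_k^{m_k}$ be the product of the selected variables. There is no cancellation in the product of the factors, so $v_d\neq0$. Also $m_k\geq1$ for $1\leq k\leq d-1$, with equality when $k$ is a left index.

Now fix an edge, and let $z_k$ be $x$ or $y$ according as $k$ is left or right. In other words, we go back and forth along this one edge. We have $[v_d]^n_{Q^d_{z_d},t}\sim h(z_d)\lambda(t)^D$. By Fubini's theorem we may iterate \eqref{two} for almost every edge, and we obtain
\[
h(z_d)\lambda(t)^D\lesssim\cJ(z_0)\prod_{k=0}^{d-1}\kappa^k_{z_k}(t)\,\theta^k_{z_k}(t)^{m_k}.
\]
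The product has $D$ factors, of which $D-d$ are $\theta$'s. A left index $k<d$ contributes two factors if $k\geq1$, and one if $k=0$. So $d-1$ factors belong to $x$ if the terminal side is the left, and $d$ factors if it is the right.

Set aside one factor $\theta_{z'}:=\theta^{d-1}_{z_{d-1}}$. In both cases $d-1$ factors remain at $x$ and $D-d$ remain at $y$. Let $A$ be a small constant multiple of the sum of $\kappa^k_x+N^{-1}\theta^k_x$ over the left indices $k<d$, and define $B$ in the same way from the right indices. Then \eqref{gi} holds, and the integral bounds follow from Lemmas \ref{avg} and \ref{bern}.
\end{proof}

\section{Application to the Convolution Operator}

Inequality \eqref{gi} is a pointwise factorisation of the kind studied in \cite{CHV}, and it yields the strong-type bound directly.

\begin{proof}[Proof of Theorem \ref{main}]
The adjoint of $T_\Gamma$ is $T_{-\Gamma}$, so by duality and interpolation it suffices to treat $(p_d,q_d)$. By monotone convergence we may restrict $t$ to a compact set containing no pole. Let $\Omega$ be the set of all the corresponding edges. Let $f,g\geq0$ be bounded Borel functions with $\|f\|_p=\|g\|_{q'}=1$.

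Apply Proposition \ref{point} with $h=f^p$ and the left side terminal. Put $\widetilde B=B+N^{-1}\theta_y$, so that $\int\widetilde B\,dt\lesssim1$. By \eqref{bezout},
\[
f(x)^p\lambda(t)^D\lesssim N^DA(x,t)^{d-1}\widetilde B(y,t)^{D-d+1}.
\]
Take $D$-th roots, and note that $1-p/D=p/q$ and $(d-1)/D=1/q$. H\"older's inequality then gives
\[
\langle T_\Gamma f,g\rangle=\iint f(x)g(y)\lambda(t)\,dx\,dt
\lesssim N\iint\big(f(x)^pA\big)^{1/q}\big(g(y)^{q'}\widetilde B\big)^{1/q'}dx\,dt\lesssim N .
\]

For the lower bound take $\Gamma=(P,P^2,\dots,P^d)$, where $P$ is the Chebyshev polynomial of degree $m=\lfloor N/d\rfloor$. Then $\lambda\sim|P'|^n$, and $P$ takes almost every value in $\{s\in\K:|s|\leq1\}$ exactly $m$ times on $\K$. If $f$ is the characteristic function of a sufficiently large fixed ball about the origin, then $T_\Gamma f\gtrsim m$ on the unit ball.
\end{proof}

\section{Application to Lorentz Spaces}

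In this section $\Gamma$ is a polynomial curve with $L_\Gamma\not\equiv0$, and constants may depend on $N$. We use Proposition \ref{point} to locate the sets which nearly saturate Theorem \ref{main}, and deduce that sets of very different measures have almost disjoint images. This strategy goes back to Christ \cite{C2}; see also \cite{S1}.

Given $0<\varepsilon\leq\frac12$, write $X\la Y$ for $X\leq\varepsilon^{-C}Y$, and $X\approx Y$ for $X\la Y\la X$. For symmetric convex bodies, $K_1\approx K_2$ means $\varepsilon^CK_1\subset K_2\subset\varepsilon^{-C}K_1$. The exponents $C$ in a conclusion may depend on those in the hypotheses.

Let $Z$ be the set of complex zeros of $t\,\Gamma_1'(t)L_\Gamma(t)$, and put $\rho(t)=\dist(t,Z)$. Any polynomial $P$ whose zeros lie in $Z$ satisfies
\begin{equation}\label{doubling}
|P(s)|\leq\big(1+|s-t|/\rho(t)\big)^{\deg P}|P(t)|\qquad(s\in\C).
\end{equation}
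Define the boxes
\[
\cB(t,r)=\Big\{\sum_{k=1}^dc_kr^k\Gamma^{(k)}(t):c_k\in\K,\ |c_k|\leq1\Big\},\qquad\text{so that}\quad|\cB(t,r)|\sim(r^n\lambda(t))^D .
\]
Part (ii) of the next lemma is a variant of \cite[Lemma 2.2]{S3}. Part (iii) uses gap and dyadic regions like those of \cite{DW}.

\begin{lemma}\label{boxes}
\begin{itemize}
\item[(i)] $\sigma\{t:\rho(t)^n\lambda(t)\leq a\}\lesssim a$ for all $a>0$.
\item[(ii)] If $r\lesssim\rho(t)$ and $|s-t|\la r$, then $r\Gamma'(s)\in\varepsilon^{-C}\cB(t,r)$.
\item[(iii)] $\K\setminus Z$ is a union of $O(1)$ Borel sets $U$, independent of $\varepsilon$, with the following property. If $t_1,t_2\in U$, $r_i\lesssim\rho(t_i)$ and $\delta_1\cB(t_1,r_1)\approx\delta_2\cB(t_2,r_2)$, then $\delta_1\approx\delta_2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\zeta\in Z$ let $V_\zeta=\{t\in\K:\rho(t)=|t-\zeta|\}$.

(i) On $V_\zeta$ we have $|t-\zeta'|\sim|t-\zeta|+|\zeta-\zeta'|$ for all $\zeta'\in Z$. So $\lambda(t)\sim\omega(|t-\zeta|)$ there, with $\omega$ continuous and nondecreasing. The part of the set in $V_\zeta$ lies in $\{|t-\zeta|\leq R\}$, where $R^n\omega(R)=Ca$. It therefore has $\sigma$-measure $O(a)$.

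(ii) Let $\gamma(w)$ be the coordinate vector of $r\Gamma'(t+rw)$ in the basis $(r^k\Gamma^{(k)}(t))_{k=1}^d$. The Wronskian of its components is $L_\Gamma(t+rw)/L_\Gamma(t)$, which is $O(1)$ on the unit disc by \eqref{doubling}. The Wronskian of $d$ polynomials is a linear function of the $d\times d$ minors of their coefficient matrix, and it is nonzero when the polynomials are independent. By compactness of the Grassmannian, all these minors are therefore $O(1)$. Since $\gamma^{(k)}(0)=e_k$ for $k<d$, all the coefficients of $\gamma$ are $O(1)$. Hence $|\gamma(w)|\la1$ when $|w|\la1$.

(iii) Let $\phi=\ell\circ\Gamma'$, where $\ell$ is a complex-valued linear functional. Call $\phi$ \emph{regular} on $U$ if $|\phi^{(k)}|\lesssim\rho^{-k}|\phi|$ on $U$ for all $k$. In that case $\sup_{\cB(t_i,r_i)}|\ell|\sim r_i|\phi(t_i)|$, so the hypothesis gives
\begin{equation}\label{width}
\delta_1r_1|\phi(t_1)|\approx\delta_2r_2|\phi(t_2)| .
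\end{equation}

It suffices to divide each $V_\zeta$ into sets on which the hypothesis forces $\rho(t_1)\approx\rho(t_2)$. Indeed, we then have $|t_1-t_2|\la\rho(t_i)$, so \eqref{doubling} gives $|\Gamma_1'(t_1)|\approx|\Gamma_1'(t_2)|$ and $\lambda(t_1)\approx\lambda(t_2)$. As $\Gamma_1'$ is regular everywhere, \eqref{width} gives $\delta_1r_1\approx\delta_2r_2$. Comparing volumes gives $\delta_1^dr_1^D\approx\delta_2^dr_2^D$. Since $D\neq d$, it follows that $\delta_1\approx\delta_2$.

Expand $\Gamma_1'$ and $\Gamma_2'$ in powers of $t-\zeta$, and let $c_{ij}$ be the $2\times2$ minors of the coefficient matrix. They are not all zero. Divide $(0,\infty)$ into $O(1)$ intervals, on each of which a single pair $i\neq j$ maximises $|c_{ij}|R^{i+j}$. Fix one of these intervals, with ends $R_-$ and $R_+$. The span of $\Gamma_1'$ and $\Gamma_2'$ contains
\[
\phi=\sum_k\frac{c_{kj}}{c_{ij}}(t-\zeta)^k,\qquad\psi=\sum_k\frac{c_{ik}}{c_{ij}}(t-\zeta)^k .
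\]
On the part of $V_\zeta$ where $CR_-\leq\rho\leq R_+/C$, maximality bounds the $k$-th term of $\phi$ by $C^{-|k-i|}\rho^i$, and similarly for $\psi$. For large $C$, both are regular there, with $|\phi|\sim\rho^i$ and $|\psi|\sim\rho^j$. The two instances of \eqref{width} then give $\rho(t_1)\approx\rho(t_2)$. The rest of the interval yields at most two sets, on each of which $\rho$ is constant up to the factor $C$.
\end{proof}

By the triangle inequality and monotone convergence, we may restrict $t$ to a bounded part of one such set $U$. Call the resulting operator $T$. For a set $E$ of left vertices and a set $F$ of right vertices, both of finite positive measure, put
\[
\cT=\langle T\chi_E,\chi_F\rangle,\qquad\alpha=\cT/|F|,\qquad\beta=\cT/|E|,\qquad\mu=\max(\alpha,\beta).
\]
The two endpoints of Theorem \ref{main} give
\begin{equation}\label{rwt}
|E|\gtrsim\alpha^{D-d+1}\beta^{d-1},\qquad|F|\gtrsim\alpha^{D-d}\beta^d,\qquad|E|\gtrsim\alpha^d\beta^{D-d}.
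\end{equation}
Call the pair \emph{quasi-extremal} if $\cT\ga|E|^{1/p}|F|^{1/q'}$. The first two relations in \eqref{rwt} then hold with $\approx$.

\begin{lemma}\label{structure}
Let $G$ be one of $E,F$, and let $H$ be the other. Put $b=\cT/|H|$ and $\delta=(b/\mu)^{1/n}$.
\begin{itemize}
\item[(i)] Every convex set containing $G$ has measure $\gtrsim b^d\mu^{D-d}$.
\item[(ii)] If the pair is quasi-extremal, then there are $t_0\in U$ and $r\lesssim\rho(t_0)$, with $r^n\lambda(t_0)=\mu$, such that some translate of $\varepsilon^{-C}\delta\cB(t_0,r)$ meets $G$ in measure $\ga|G|$. Here $|\delta\cB(t_0,r)|\sim b^d\mu^{D-d}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $b<\mu$, this follows from the last two bounds in \eqref{rwt}. Suppose $b=\mu$, and let $K\supset G$ be convex and of finite measure. Some vertex of $H$ is joined to $G$ by parameters of $\sigma$-measure at least $b$. So $\sigma\{t:\Gamma(t)\in K'\}\geq b$ for some translate $K'$ of $\pm K$. Then $T_\Gamma\chi_{K'-K'}\geq b$ on $K'$. Since $|K'-K'|\lesssim|K|$, Theorem \ref{main} gives $b\lesssim|K|^{1/D}$.

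(ii) Write $r_a(t)=(a/\lambda(t))^{1/n}$. Let $\Omega$ be the set of edges from $E$ to $F$ which occur in $T$. It has mass $\cT$ for the measure $\lambda\,dx\,dt$. If $\int A(x,t)\,dt\lesssim1$ for all $x$, then the edges of $\Omega$ with $A>C\lambda/\beta$ have mass $O(\cT/C)$. The same is true on the right with $\alpha$ in place of $\beta$. By Lemma \ref{boxes}(i), the edges with $\rho^n\lambda\leq\mu/C$ also have mass $O(\cT/C)$.

Apply \eqref{gi} and \eqref{bezout} twice, once with $h=\chi_E$ and the left side terminal, and once with $h=\chi_F$ and the right side terminal. On a set of edges of mass at least $\cT/2$ we obtain
\[
r_\mu(t)\lesssim\rho(t),\qquad
\theta_y(t)\gtrsim\frac{\lambda\,\alpha^{D-d}\beta^{d-1}}{|E|}\ga\frac\lambda\alpha,\qquad
\theta_x(t)\gtrsim\frac{\lambda\,\alpha^{D-d}\beta^{d-1}}{|F|}\ga\frac\lambda\beta .
\]
By Lemma \ref{bern}, such a $t$ is within $\varepsilon^{-C}r_\alpha(t)$ of one of $O(1)$ points depending on $y$. It is also within $\varepsilon^{-C}r_\beta(t)$ of one of $O(1)$ points depending on $x$. Pigeonhole at each $y$, and then at each $x$. This gives a subset $\Omega'$ of mass $\gtrsim\cT$ on which
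\[
|t-\zeta_y|\la r_\alpha(t),\qquad|t-\zeta_x|\la r_\beta(t).
\]
The centres $\zeta_x,\zeta_y$ can be taken from a countable dense subset of $\C$, which makes the choice measurable.

Suppose that two edges of $\Omega'$ share a vertex, and label their parameters so that $\lambda(t)\leq\lambda(t')$. Then $|t-t'|\la r_\mu(t)\lesssim\rho(t)$, so $\lambda(t')\approx\lambda(t)$ by \eqref{doubling}. If the common vertex is in $H$, then $|t-t'|\la r_b(t)=\delta r_\mu(t)$.

Now apply \eqref{gi} to $\Omega'$, with $h=\chi_G$ and the side of $G$ terminal. On a set of edges of positive mass we have $A\lesssim\lambda/\beta$, $B\lesssim\lambda/\alpha$ and $\theta_{z'}\lesssim\lambda/b$. Hence some $z_0$ satisfies
\[
\cJ(z_0)\gtrsim\beta^{d-1}\alpha^{D-d}b\ga|G| .
\]
Let $t_0$ be the parameter of an edge of $\Omega'$ at $z_0$, and put $r=r_\mu(t_0)$. Along any path in $\Omega'$ from $z_0$ we have $\lambda(t_k)\approx\lambda(t_0)$ and $|t_k-t_0|\la r$. Group the parameters as $(t_{d-1},t_d),(t_{d-3},t_{d-2}),\dots$, ending with $(t_0,t_1)$ if $d$ is odd. The two edges of each pair meet in $H$, so their parameters differ by $\la\delta r$. By Lemma \ref{boxes}(ii), the corresponding difference $\Gamma(t_k)-\Gamma(t_{k-1})$ lies in $\varepsilon^{-C}\delta\cB(t_0,r)$. Thus $z_d$ lies in a fixed translate $K$ of $\varepsilon^{-C}\delta\cB(t_0,r)$, and \eqref{bezout} gives $|G\cap K|\ga|G|$.
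\end{proof}

\begin{lemma}\label{sep}
Suppose $T\chi_{H_i}\geq\eta|H_i|^{1/p}|G|^{-1/q}$ on $G$ for $i=1,2$, and $|H_1|\leq|H_2|$. Then $\eta\lesssim(|H_1|/|H_2|)^c$ for some $c=c(d,N)>0$. The same holds with $(T^*,q',p')$ in place of $(T,p,q)$.
\end{lemma}

\begin{proof}
Theorem \ref{main} gives $\eta\lesssim1$. So it suffices to show that $|H_1|\approx|H_2|$, where $\varepsilon=\min(\eta,\frac12)$. Every subset of $G$ of measure $\ga|G|$ forms a quasi-extremal pair with $H_i$. Up to $\approx$, the parameters $b_i,\mu_i,\delta_i$ of this pair do not depend on the subset.

Apply Lemma \ref{structure}(ii) to $G$ and $H_1$, and then to the resulting part of $G$ and $H_2$. We obtain bodies $K_i=\delta_i\cB(t_i,r_i)$, and translates of $\varepsilon^{-C}K_1$ and $\varepsilon^{-C}K_2$ whose intersection meets $G$ in measure $\ga|G|$. By Lemma \ref{structure}(i), this intersection has measure $\ga|K_i|$ for both $i$. Passing to its difference set gives $|K_1\cap K_2|\ga|K_i|$.

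A symmetric convex subset of $K_i$ of measure $a|K_i|$ contains $c\,aK_i$. Hence $K_1\approx K_2$, and Lemma \ref{boxes}(iii) gives $\delta_1\approx\delta_2$. Comparing volumes gives $\mu_1\approx\mu_2$, and so $b_1\approx b_2$. Finally $b_i\approx|H_i|^{-1/p'}|G|^{1/q'}$ for $T$, and $b_i\approx|H_i|^{-1/q}|G|^{1/p}$ for $T^*$. In either case $|H_1|\approx|H_2|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lorentz}]
We first show that $T:L^{p,q}\to L^q$. Any $f\in L^{p,q}$ satisfies $|f|\leq\sum_{j\in\Z}c_j2^{-j/p}\chi_{E_j}$, with $|E_j|=2^j$, $c_j\geq 0$ and $\|(c_j)\|_{\ell^q}\lesssim\|f\|_{p,q}$. We may assume that the sum is finite. Put $u_j=2^{-j/p}T\chi_{E_j}$ and $G_{jl}=\{2^l\leq u_j<2^{l+1}\}$. For dyadic $\eta\lesssim1$ put
\[
\mathcal L_j=\{l:\eta\leq2^l|G_{jl}|^{1/q}<2\eta\},\qquad u_j^\eta=\sum_{l\in\mathcal L_j}2^l\chi_{G_{jl}},\qquad m=\log(2+1/\eta).
\]
Then $u_j\leq2\sum_\eta u_j^\eta$ almost everywhere.

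To count $\mathcal L_j$, consider for $l\in\mathcal L_j$ the set
\[
E_{jl}=\{x\in E_j:T^*\chi_{G_{jl}}(x)\geq\tfrac\eta2|G_{jl}|^{1/q'}|E_j|^{-1/p'}\}.
\]
We have $\langle T\chi_{E_{jl}},\chi_{G_{jl}}\rangle\geq\frac\eta2|E_j|^{1/p}|G_{jl}|^{1/q'}$, so $|E_{jl}|\gtrsim\eta^p|E_j|$ by Theorem \ref{main}. Since $|G_{jl}|\sim\eta^q2^{-lq}$, Lemma \ref{sep} for $T^*$ gives
\[
|E_{jl}\cap E_{jl'}|\lesssim\eta^{-p'}2^{-c|l-l'|}|E_j| .
\]
So within one residue class of $l$ modulo $\lceil Cm\rceil$, each $E_{jl}$ has half of its measure outside all the others. It follows that $\#\mathcal L_j\lesssim m\eta^{-p}$, and hence $\|u_j^\eta\|_q^q\lesssim m\eta^{q-p}$.

Next, for $l\in\mathcal L_j$ and $l'\in\mathcal L_{j'}$, Lemma \ref{sep} for $T$ gives
\[
|G_{jl}\cap G_{j'l'}|\lesssim\eta^{-q}2^{-c|j-j'|}\max(|G_{jl}|,|G_{j'l'}|).
\]
Take the geometric mean of this and the trivial bound $\min(|G_{jl}|,|G_{j'l'}|)$, and sum over $l,l'$ with the weights $2^{(l+l')q/2}$. Using also the Cauchy--Schwarz inequality, we get
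\[
\int(u_j^\eta u_{j+k}^\eta)^{q/2}\lesssim\min\big(m\eta^{q-p},\,\eta^{-C}2^{-c|k|}\big).
\]
Comparing each term with the largest one shows that, pointwise,
\[
\sum_jc_ju_j^\eta\leq\sum_{k\in\Z}\max_j\,(c_ju_j^\eta\,c_{j+k}u_{j+k}^\eta)^{1/2}.
\]
Therefore
\[
\Big\|\sum_jc_ju_j^\eta\Big\|_q\leq\sum_k\Big(\sum_j(c_jc_{j+k})^{q/2}\int(u_j^\eta u_{j+k}^\eta)^{q/2}\Big)^{1/q}\lesssim m^2\eta^{1-p/q}\|(c_j)\|_{\ell^q}.
\]
As $p<q$, we can sum over $\eta$, and so $T:L^{p,q}\to L^q$.

The same argument gives $T^*:L^{q',p'}\to L^{p'}$, that is, $T:L^p\to L^{q,p}$. Complex interpolation gives $T:L^{p,w}\to L^{q,w}$ for $p\leq w\leq q$. Under the hypotheses of the theorem, one such $w$ satisfies $u\leq w\leq v$. This proves the estimate.

For necessity we use the standard examples; compare \cite{S1,CH}. Let $\Gamma$ be the moment curve, let $F$ be the ball of radius $\delta\leq1$ about $0$, and let $E$ be the $\delta$-neighbourhood of $\{-\Gamma(t):|t|\leq1\}$. Then $|F|\sim\delta^{nd}$, $|E|\sim\delta^{n(d-1)}$, and $T_\Gamma\chi_E\gtrsim|E|^{1/p}|F|^{-1/q}$ on $F$. The dilations $(x_k)\mapsto(r^kx_k)$ preserve this last inequality. So, up to constants, it can be arranged with any prescribed measures $|E|\geq|F|$.

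Take $M$ widely separated translates $(E_j,F_j)$ of such pairs, and let $f=\sum|E_j|^{-1/p}\chi_{E_j}$. Then $T_\Gamma f\gtrsim\sum|F_j|^{-1/q}\chi_{F_j}$. The norm $\|f\|_{p,u}$ is comparable to $M^{1/u}$ if the $|E_j|$ are lacunary, and to $M^{1/p}$ if they are all comparable. The analogous statement holds for the $F_j$. Making both sequences lacunary forces $u\leq v$. Making only $|E_j|$ lacunary forces $u\leq q$, and making only $|F_j|$ lacunary forces $v\geq p$.
\end{proof}

\section{Real Curves of Finite Smoothness}

Now $\K=\R$, and Lemma \ref{bern} is no longer available. We keep the language of edges, and use paths with monotone parameters. Such paths were used in \cite{DS}, where the idea is credited to Gressman. We combine them with the entropy formulation of Lebesgue space inequalities \cite{CC}. The key point is that arbitrary weights cannot be unfavourable to both the increasing and the decreasing paths.

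Let $\pi$ be a probability density on the edges, and let $\E$ denote expectation. Given a side $s$ and a random edge $e$ with law $\pi$, let $e'$ be a conditionally independent copy of $e$, given its vertex on the side $s$. Write $t,t'$ for their parameters. For $\Psi\in L^1(\pi)$ bounded above, put
\[
\cA_s^\pm\Psi(e)=\log\E\big[\exp(\Psi(e'))\,\chi_{\{\pm(t'-t)>0\}}\,\big|\,e\big].
\]

\begin{lemma}\label{chain}
Let $w_1,\dots,w_D\in L^1(\pi)$ be bounded above, and let $s_1,\dots,s_D$ be sides. Put $\Phi_0^\pm=0$ and $\Phi_i^\pm=\cA^\pm_{s_i}(\Phi^\pm_{i-1}+w_i)$. Then
\[
\max_\pm\E\Phi_D^\pm\geq\sum_i\E w_i-C_d .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{logloss}
\E(\Psi-\cA^\pm_s\Psi)_+\lesssim\log\big(2+\E|\Psi(e)-\Psi(e')|\big).
\end{equation}
Let $\nu=\lfloor\Psi\rfloor$. Given $e$, let $P(e)$ be the probability that $\nu(e')=\nu(e)$. Let $V(e)$ be the probability that $\pm(t'-t)>0$, conditioned further on this event. Then
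\[
(\Psi-\cA^\pm_s\Psi)_+\leq1-\log P-\log V .
\]
The conditional laws of $t$ have no atoms, so $V$ is uniform on $(0,1)$ and $\E(-\log V)=1$. Given the vertex, the mean of $-\log P$ is the entropy of $\nu$. Compare the law of $\nu$ with the distribution $c(1+|\nu-\nu_0|)^{-2}$ on $\Z$. Gibbs' inequality bounds the entropy by $C$ plus the conditional mean of $2\log(1+|\nu-\nu_0|)$, for every integer $\nu_0$. Taking $\nu_0=\nu(e')$, averaging, and using Jensen's inequality gives \eqref{logloss}. In particular, all the $\Phi_i^\pm$ are integrable and bounded above.

Put $\Psi_i^\pm=\Phi^\pm_{i-1}+w_i$, $R_i^\pm=\Phi_i^\pm-\Psi_i^\pm$ and $R=\sum_{i,\pm}\E|R_i^\pm|<\infty$. Since $\Phi_i^\pm=\sum_{j\leq i}(w_j+R_j^\pm)$, any two of the four functions $\Psi_i^\pm,\Phi_i^\pm$ differ by at most $R$ in $L^1(\pi)$.

When the vertex on the side $s_i$ is fixed, $\Phi_i^+$ is nonincreasing in $t$ and $\Phi_i^-$ is nondecreasing in $t$. So if $e,e'$ share that vertex, every function $\Psi$ satisfies
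\[
|\Psi(e)-\Psi(e')|\leq\sum_\pm\big(|\Psi-\Phi_i^\pm|(e)+|\Psi-\Phi_i^\pm|(e')\big).
\]
For $\Psi=\Psi_i^+$ or $\Psi_i^-$, the right side has mean at most $4R$. By \eqref{logloss}, the negative part of each $R_i^\pm$ therefore has mean $O(\log(2+R))$. We conclude that
\[
\E\Phi_D^++\E\Phi_D^--2\sum_i\E w_i=\sum_{i,\pm}\E R_i^\pm\geq R-C\log(2+R)\geq-C' .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}(a)]
We may replace $I$ by a compact subinterval. Put $a_k=|L_{k-1}L_{k+1}|/L_k^2$ for $0\leq k<d$, where $L_{-1}=L_0=1$. Then $\prod_ka_k^{d-k}=\lambda^D$. We use the integral formula for the Jacobian from \cite{DW}, which holds for $C^d$ curves satisfying (a); see \cite[Section 6]{DS}. For $t_1<\dots<t_d$ it reads
\begin{equation}\label{GT}
|J(t_1,\dots,t_d)|=\int\prod_{1\leq i\leq j\leq d}a_{j-i}(t_{ij})\prod_{i<j}dt_{ij},
\end{equation}
where $t_{ii}=t_i$, and the integration is over $t_{i,j-1}<t_{ij}<t_{i+1,j}$ for $i<j$. For $t_1>\dots>t_d$ the same holds with all the inequalities reversed.

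We also need the known fact that $\sum_k(-1)^k\Gamma(t_k)$ is injective on increasing tuples, and hence on decreasing ones. We recall Steinig's argument; compare \cite{DW}. If two distinct tuples had the same image, then $\int\xi\,\Gamma'=0$ for the step function $\xi=\sum_k(-1)^k(\chi_{(-\infty,t_k]}-\chi_{(-\infty,t_k']})$. This function is nonzero, integer-valued and compactly supported, with total variation at most $2d$. It therefore changes sign at $m\leq d-1$ points $s_1,\dots,s_m$. Let $\gamma=(\Gamma_1,\dots,\Gamma_{m+1})$. By \eqref{GT} for $\gamma$, the function $\det(\gamma'(s_1),\dots,\gamma'(s_m),\gamma'(s))$ vanishes only at these points and changes sign at each of them. Its integral against $\xi$ is then nonzero, a contradiction.

Let $f,g\geq0$ be simple functions of bounded support with $\|f\|_p=\|g\|_{q'}=1$, and suppose that $\cT=\langle T_\Gamma f,g\rangle>0$. Define
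\[
\pi=f(x)g(y)\lambda(t)/\cT .
\]
Let $\pi_1(x)$ and $\pi_2(y)$ be the densities of $x$ and $y$. Then $A=\pi/\pi_1$ and $B=\pi/\pi_2$ are the conditional densities of $t$. On $\{\pi>0\}$, the functions $\log\pi$ and $\log a_k$ are bounded. The functions $\log\pi_1$ and $\log\pi_2$ are bounded above and belong to $L^1(\pi)$.

Consider paths $z_0,\dots,z_d$ with $z_d$ on the left. List the $D$ variables of \eqref{GT} as
\[
t_{11};\quad t_{12},t_{22};\quad t_{13},t_{23},t_{33};\quad\dots;\quad t_{1d},\dots,t_{dd}.
\]
For each left index $k$ with $1\leq k\leq d-1$, move $t_{kk}$ to the place immediately before $t_{k,k+1}$. Call the new list $\tau_1,\dots,\tau_D$, and put $\ell(m)=j-i$ if $\tau_m=t_{ij}$. The conditions $\tau_1<\dots<\tau_D$ imply all the inequalities in \eqref{GT}.

If $\tau_m$ comes after $t_k$ and no later than $t_{k+1}$, let $\mathbf e_m$ be the edge at $z_k$ with parameter $\tau_m$. For $\tau_1=t_1$ we take $k=0$. Let $\mathbf e_0$ be any edge at $z_0$. Then $\mathbf e_{m-1}$ and $\mathbf e_m$ share the vertex $z_k$, and the left vertex of $\mathbf e_D$ is $z_d$. A left vertex $z_k$ with $1\leq k\leq d-1$ receives exactly the two variables $t_{k,k+1}$ and $t_{k+1}$, while $z_0$ receives one. So exactly $d-1$ of the variables are attached to left vertices.

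Put $C_m=A$ or $C_m=B$ according as $\tau_m$ is attached to a left or a right vertex. Apply Lemma \ref{chain} with these sides and the weights $\log(a_{\ell(m)}/C_m)$, in the order $m=D,\dots,1$, adding $\log\pi_1(x)$ to the weight with $m=D$. Each factor $1/C_m$ cancels the conditional density in the corresponding average. So for almost every $\mathbf e_0$, by \eqref{GT} and injectivity,
\[
\exp\Phi_D^+(\mathbf e_0)\leq\int_{\tau_1<\dots<\tau_D}\pi_1(z_d)\prod_ma_{\ell(m)}(\tau_m)\,d\tau
\leq\int_{t_1<\dots<t_d}\pi_1(z_d)\,|J|\,dt\leq1 .
\]
In the same way $\Phi_D^-\leq0$. The lemma now gives
\[
C\geq\E\log\frac{\pi_1\lambda^D}{A^{d-1}B^{D-d+1}}=D\,\E\log\frac{\pi_1^{1/p}\pi_2^{1/q'}\lambda}{\pi}.
\]
Since $\lambda/\pi=\cT/(fg)$, this says that
\[
\log\cT\leq\frac CD+\frac1p\,\E\log\frac{f^p}{\pi_1}+\frac1{q'}\,\E\log\frac{g^{q'}}{\pi_2}.
\]
Both expectations are nonpositive by Jensen's inequality, so $\cT\lesssim1$.
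\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}(b)]
It suffices to integrate over $(a,b)$, where $[a,b]\subset I$. Put $\Gamma_0=1$. By hypothesis, no nontrivial combination of $\Gamma_0,\dots,\Gamma_d$ has more than $d$ zeros in $[a,b]$. Let $\phi_i$ be the convolution of $\Gamma_i\chi_{[a,b]}$ with a Gaussian of integral one. It is a classical consequence of the total positivity of the Gaussian kernel that no nontrivial combination of the $\phi_i$ has more than $d$ real zeros, counted with multiplicity \cite[Chapter I]{KS}. As the Gaussian concentrates, $(\phi_1,\dots,\phi_d)/\phi_0$ tends to $\Gamma$ in $C^d$ on compact subsets of $(a,b)$. By Fatou's lemma, applied with continuous $f\geq0$, we may thus assume that $\Gamma$ is smooth and that (b) holds with multiplicities counted.

In particular $L_d$ has no zeros. The operator norm is invariant under invertible affine maps of $\R^d$, so we may also assume that $\Gamma_k$ vanishes at $a$ to order $d+1-k$ for $1\leq k\leq d$. A nontrivial combination of $\Gamma_1,\dots,\Gamma_k$ then has at most $k-1$ zeros in $(a,b)$, counted with multiplicity. Hence the Wronskian $W_k$ of $\Gamma_1,\dots,\Gamma_k$ has no zeros there. As $L_k$ is the Wronskian of $1,\Gamma_1,\dots,\Gamma_k$, Jacobi's identity gives
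\[
\Big(\frac{L_k}{W_{k+1}}\Big)'=\pm\frac{W_kL_{k+1}}{W_{k+1}^2}\qquad(1\leq k<d).
\]
By Rolle's theorem and downward induction, $L_k$ has at most $d-k$ zeros in $(a,b)$. These zeros divide $(a,b)$ into $O(1)$ intervals, and part (a) applies to each of them.
\end{proof}

\end{document}
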